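\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\HH{\mathcal H}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\na{\nabla}
\def\vphi{\varphi}
\DeclareMathOperator{\tr}{tr}

\title{The freezing time in the supercooled Stefan problem is $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the freezing time of a solution of the supercooled Stefan problem, in its obstacle formulation, is of class $C^2$ in every dimension, singular points included. It was known to be $C^1$ and, in general, not $C^{2,\alpha}$, and its $C^{1,\alpha}$ regularity was open. The proof rests on an explicit family of traveling waves and self-similar solutions whose freezing times are quadratic polynomials. This family also gives the Hessian at each singular point. Along the way, we show that stationary singular points do not exist.
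\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
The supercooled Stefan problem
\begin{equation}\label{eq:stefan}
\pa_t\eta-\Delta\eta=\pa_t\chi_{\{\eta>0\}},\qquad \eta\geq0,
\end{equation}
describes the growth of ice in water whose temperature $-\eta$ is below the freezing point. The interface can reach infinite speed, and new ice can appear away from it. In the interior of the region that freezes in finite positive time, the function $w=\int_t^\infty\eta$ solves the parabolic obstacle problem
\begin{equation}\label{eq:obs}
\Delta w-\pa_tw=\chi_{\{w>0\}},\qquad w\geq 0,
\end{equation}
together with the condition
\begin{equation}\label{eq:mon}
\eta=-\pa_tw>0\quad\mbox{ in }\{w>0\}.
\end{equation}
This paper concerns bounded solutions of \eqref{eq:obs}--\eqref{eq:mon} in a cylinder of $\RR^d\times\RR$, $d\geq1$. We call $\Omega=\{w>0\}$ the water and $K=\{w=0\}$ the ice.

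At a point $X_0=(x_0,t_0)$ of the free boundary $\pa\Omega$, consider the rescalings
$$w_{X_0,r}(x,t)=r^{-2}w(x_0+rx,t_0+r^2t).$$
There are two possibilities \cite{CPS,B,LM}. The point is \emph{regular} if $w_{X_0,r}\to\frac12(x\cdot e)_+^2$ along a sequence $r\to0$, for some unit vector $e$. In that case $\pa\Omega$ is a smooth hypersurface near $X_0$, and $w$ is smooth up to it. Otherwise the point is \emph{singular}, and as $r\to0$ the rescalings converge, locally uniformly in $\{t\leq0\}$, to a polynomial
\begin{equation}\label{eq:p}
p(x,t)=-mt+\tfrac12Ax\cdot x,\qquad m\geq0,\quad A\geq0,\quad m+\tr A=1.
\end{equation}
A singular point is called \emph{stationary} if $m=0$.

Engelstein, Kim and Munoz \cite[Theorem 1.2]{EKM} proved that, near any free boundary point,
\begin{equation}\label{eq:EKM}
\Omega=\{t<s(x)\}\ \mbox{ with }s\in C^1,\qquad (x,s(x))\mbox{ is singular}\iff\na s(x)=0.
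\end{equation}
The function $s$ is the \emph{freezing time}, and $1/|\na s|$ is the speed of the interface. They pointed out that $s$ need not be $C^{2,\alpha}$ for any $\alpha>0$, and they asked whether \eqref{eq:EKM} can be improved, for instance to $s\in C^{1,\alpha}$.

\subsection{Main results}
We answer this question and close the gap between the two regularity classes.

\begin{theorem}\label{thm:1}
Let $w$ be a bounded solution of \eqref{eq:obs}--\eqref{eq:mon} in $B_1\times(-1,1)$ with $(0,0)\in\pa\Omega$. Then the freezing time $s$ is of class $C^2$ near the origin. Moreover, at each singular point $(x_0,s(x_0))$, with blow-up \eqref{eq:p},
\begin{enumerate}
\item $m>0$, so there are no stationary singular points;
\item $D^2s(x_0)$ is the unique symmetric matrix $S\geq0$ such that
\begin{equation}\label{eq:AS}
A=\int_0^\infty S(I+2\lambda S)^{-1}\,\frac{e^{-\lambda}}{\sqrt{\det(I+2\lambda S)}}\,d\lambda .
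\end{equation}
\end{enumerate}
\end{theorem}

By the observation from \cite{EKM} recalled above, $C^2$ cannot be replaced by $C^{2,\alpha}$. Statement (1) was proved in \cite{EKM} when $\dim\ker A$ is $0$ or $d-1$, hence for $d\leq2$. For the other stationary points, that paper gives dimension bounds.

The local theory of \eqref{eq:obs} is due to Caffarelli, Petrosyan and Shahgholian \cite{CPS}, and singular points were studied in \cite{B,LM}. For the melting problem, in which $\pa_tw\geq0$, the singular set was analyzed by Figalli, Ros-Oton and Serra \cite{FRS}. There the melting time is in general only Lipschitz. For the supercooled problem, singularities in one dimension were described by Herrero and Vel\'azquez \cite{HV}. A class of weak solutions of \eqref{eq:stefan} in higher dimensions to which the present setting applies is studied in \cite{CKM}. One may also compare Theorem \ref{thm:1} with the results of Colding and Minicozzi \cite{CM1,CM2}: the arrival time of a mean convex mean curvature flow is twice differentiable everywhere, but it is $C^2$ only in very special cases.

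The reason for the better behavior here is an explicit formula, which we obtain by the method of Caffarelli, Mellet and Sire \cite{CMS}. They found the traveling wave of a boundary combustion problem as a function of the single parabolic coordinate $\mathrm{Re}\sqrt z$, and then used that wave to control solutions which are not explicit. We replace their parabolas by the level sets of the inf-convolutions of a quadratic polynomial. Let $q$ be a convex polynomial on $\RR^d$ of degree at most two, let $S=D^2q$, and set
\begin{gather}
q_\lambda(x)=\min_{y}\Big\{q(y)+\frac{|x-y|^2}{4\lambda}\Big\},\qquad
\vphi(\lambda)=\frac{e^{-\lambda}}{\sqrt{\det(I+2\lambda S)}},\notag\\
W_q(x,t)=\int_0^\infty\big(q_\lambda(x)-t\big)_+\,\vphi(\lambda)\,d\lambda.\label{eq:W}
\end{gather}
We denote by $G(x,\tau)=(4\pi\tau)^{-d/2}e^{-|x|^2/4\tau}$ the heat kernel, and we write
$$\|f\|_\tau^2=\int_{\RR^d}f(x,-\tau)^2\,G(x,\tau)\,dx.$$

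\begin{proposition}\label{prop:explicit}
The function $W_q$ solves \eqref{eq:obs}--\eqref{eq:mon} in $\RR^{d+1}$, and its freezing time is $q$. Furthermore, if $p$ is as in \eqref{eq:p} with $m>0$, then:
\begin{enumerate}
\item Equation \eqref{eq:AS} has a unique symmetric solution $S=\mathcal S(A)\geq0$, and $\mathcal S$ is continuous.
\item If $q=\frac12\mathcal S(A)x\cdot x$, then $W_q=p$ for $t\leq0$.
\item For every affine function $\ell(x)$ there is a polynomial $q$ with $D^2q=\mathcal S(A)$ such that $\|W_q-p-\ell\|_\tau\to0$ as $\tau\to\infty$.
\end{enumerate}
\end{proposition}

The solutions themselves are classical. If $\na q(0)$ is not in the range of $S$, then $W_q$ is a traveling wave, namely a needle crystal of Ivantsov \cite{I} and Horvay--Cahn \cite{HC}. Otherwise it is a translate of one of the growing ellipsoids (or cylinders) of Ham \cite{H}. What matters for us is that all the solutions attached to a given $p$ have the \emph{same constant Hessian} $\mathcal S(A)$. They are the only profiles that appear near a singular point:

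\begin{proposition}\label{prop:as}
Let $X_n=(x_n,s(x_n))$ be regular points converging to a singular point $(x_0,s(x_0))$. Let $\rho_n=|\na s(x_n)|$ and assume that $\na s(x_n)/\rho_n\to\beta$. Then $w_{X_n,\rho_n}\to W_q$ locally uniformly, where
$$q(x)=\beta\cdot x+\tfrac12D^2s(x_0)x\cdot x.$$
\end{proposition}

\begin{remark}
Theorem \ref{thm:1} shows that the principal curvatures of the interface are bounded by a constant times its speed, up to the singular set. It also characterizes the singular points as the places where the water is still strictly supercooled when it freezes. Indeed, as $t\uparrow s(x_0)$, the function $\eta(x_0,t)$ tends to $0$ at a regular point and to $m>0$ at a singular point.
\end{remark}

\medskip
\paragraph{\bf Outline of the paper}
Section \ref{sec:expl} contains the explicit computations. In Section \ref{sec:conv} we prove that the ice is semiconvex in space and time, by combining a second difference estimate (compare the bound on $\pa_{tt}w$ in \cite{FRS}) with a comparison argument of Caffarelli \cite{C}. Theorem \ref{thm:1} is proved in Section \ref{sec:proof}. We first exclude stationary points by following a one-sided bound on $D^2w/\eta$ through the scales, somewhat as in White's convexity theorem \cite{Wh}. We then identify the limits with moving centers. For this we use a variant of Monneau's formula \cite{M}, a splitting into modes as in \cite{FK}, and a comparison with an explicit solution having the same expansion at infinity, a strategy used for the elliptic problem in \cite{EFW}. Proposition \ref{prop:as} is proved in Section \ref{sec:last}.

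Throughout, $\HH=\Delta-\pa_t$. For $X=(x,t)$ we write $Q_r(X)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r^-(X)=B_r(x)\times(t-r^2,t]$, and we omit $X$ when it is the origin.

\section{Explicit solutions of \eqref{eq:obs}: Proof of Proposition \ref{prop:explicit}}\label{sec:expl}

\subsection{Traveling waves and self-similar solutions}
Write $q=q(0)+\beta\cdot x+\frac12Sx\cdot x$ and $R_\lambda=(I+2\lambda S)^{-1}$. Then
\begin{equation}\label{eq:ql}
q_\lambda(x)=q(0)-\lambda R_\lambda\beta\cdot\beta+R_\lambda\beta\cdot x+\tfrac12SR_\lambda x\cdot x,
\qquad \pa_\lambda q_\lambda=-|\na q_\lambda|^2 .
\end{equation}
Where $\na q_\lambda\neq0$, the equation $q_\lambda(x)=t$ defines a coordinate $\lambda(x,t)$, and \eqref{eq:ql} gives $\HH\lambda=(1+\tr SR_\lambda)|\na\lambda|^2$. As in \cite{CMS}, the heat equation for $\eta=\Phi(\lambda)$ therefore reduces to an ordinary differential equation for $\vphi=\Phi'$, and the Stefan condition fixes the initial value:
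\begin{equation}\label{eq:ode}
\vphi'=-(1+\tr SR_\lambda)\,\vphi,\qquad\vphi(0)=1.
\end{equation}
The solution is the function $\vphi$ in \eqref{eq:W}. For example, take $d=2$ and $q=x_1/c+bx_2^2/2$, and let $b\to\infty$. Then $\lambda\to c\,(\mathrm{Re}\sqrt z)^2$ with $z=x_1-ct+ix_2$, and $\Phi(\lambda)/\Phi(\infty)\to\mathrm{erf}(\sqrt c\,\mathrm{Re}\sqrt z)$, which is the wave of \cite{CMS}.

We verify the formula in a way that also covers the points where $\na q_\lambda=0$.

\begin{lemma}\label{lem:F}
If $F$ is smooth, with $F'$ and $F''$ bounded, then
$$\HH\int_0^\infty F(q_\lambda(x)-t)\,\vphi(\lambda)\,d\lambda=F'(q(x)-t).$$
\end{lemma}
\begin{proof}
By \eqref{eq:ql} and \eqref{eq:ode},
$$\vphi\,\HH\big[F(q_\lambda-t)\big]=\vphi F''|\na q_\lambda|^2+\vphi F'(1+\tr SR_\lambda)=-\pa_\lambda\big[\vphi\, F'(q_\lambda-t)\big].$$
It remains to integrate in $\lambda$.
\end{proof}

Approximating the positive part by smooth functions, we get $\HH W_q=\chi_{\{t<q(x)\}}$. Since $q_\lambda\leq q$ and $q_\lambda\to q$ as $\lambda\to0$, we have $\{W_q>0\}=\{t<q(x)\}$, and $\pa_tW_q<0$ in this set. This proves the first statement of Proposition \ref{prop:explicit}.

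\subsection{Behavior as $t\to-\infty$}
We shall use the following uniqueness estimate several times.

\begin{lemma}\label{lem:uniq}
Let $w_1,w_2$ be solutions of \eqref{eq:obs} with polynomial growth in $\{t\leq T\}$, where $T=0$ or $T=\infty$. Then for all $R>0$,
$$\sup_{Q_R\cap\{t\leq T\}}|w_1-w_2|\leq C_d\,\|w_1-w_2\|_{4R^2}.$$
\end{lemma}
\begin{proof}
The function $z=|w_1-w_2|$ is subcaloric, because $\HH(w_1-w_2)\geq0$ where $w_1>w_2$, and symmetrically. With $\tau=4R^2$, we thus have
$$z(x,t)\leq\int z(y,-\tau)\,G(x-y,t+\tau)\,dy.$$
For $(x,t)\in Q_R$ we have $\frac34\tau\leq t+\tau\leq\frac54\tau$, so $\int G(x-y,t+\tau)^2/G(y,\tau)\,dy\leq C_d$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Consider the polynomial
$$P=\int_0^\infty(q_\lambda-t)\,\vphi\,d\lambda=-mt+\tfrac12Ax\cdot x+\ell_q(x).$$
Here $m=\int\vphi$, the matrix $A$ is given by \eqref{eq:AS}, and $m+\tr A=1$ by \eqref{eq:ode}. The affine part is
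$$\ell_q(x)=mq(0)-\int_0^\infty\lambda R_\lambda\beta\cdot\beta\;\vphi\,d\lambda+\Big(\int_0^\infty R_\lambda\,\vphi\,d\lambda\Big)\beta\cdot x.$$
The last matrix is positive definite. Hence, for fixed $S$, we can make $\ell_q$ equal to any affine function by choosing $\beta$ and then $q(0)$. Moreover,
$$0\leq W_q-P=\int_0^\infty(t-q_\lambda)_+\,\vphi\,d\lambda\leq\int_0^\infty\big(t-q(0)-\beta\cdot x+\lambda|\beta|^2\big)_+e^{-\lambda}\,d\lambda .$$
If $q(0)=0$ and $\beta=0$, this vanishes for $t\leq0$. In general, at $t=-\tau<0$, it is at most $C(1+|x|)$ everywhere and at most $Ce^{-c\tau}$ where $|q(0)+\beta\cdot x|\leq\tau/2$. Therefore $\|W_q-P\|_\tau\to0$. Statements (2) and (3) of Proposition \ref{prop:explicit} will thus follow from statement (1), which we now prove.

For existence, we may assume that $A=\mathrm{diag}(a_1,\dots,a_k,0,\dots,0)$ with $a_i>0$. If $k=0$, take $S=0$. Otherwise, we look for $S=\mathrm{diag}(e^{y_1},\dots,e^{y_k},0,\dots,0)$ and set
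$$\mathcal F(y)=\int_0^\infty\big(e^{-\lambda}-\vphi(\lambda)\big)\frac{d\lambda}{\lambda}\geq0 .$$
Equation \eqref{eq:AS} reads $\na\mathcal F(y)=a$. If $b=\max_ie^{y_i}\geq1$, then
$$\mathcal F(y)\geq\int_{1/b}^1e^{-\lambda}\big(1-(2\lambda b)^{-1/2}\big)\frac{d\lambda}\lambda\geq\log b-C.$$
Since $\sum a_i=1-m$, it follows that
$$\mathcal F(y)-a\cdot y\geq m\,(\max_i y_i)_++\sum_ia_i(y_i)_--C.$$
So this function has a minimum point, which solves \eqref{eq:AS}.

Two solutions $S$ of \eqref{eq:AS} give two functions $W_q$, with $q=\frac12Sx\cdot x$, which agree for $t\leq0$. By Lemma \ref{lem:uniq} they agree everywhere, so their freezing times coincide. This proves uniqueness. Finally, $m=\int\vphi\to0$ as $|S|\to\infty$. Thus $\mathcal S(A)$ stays bounded when $m$ stays away from zero, and continuity follows from uniqueness. \qed

\section{Semiconvexity of the ice}\label{sec:conv}
We recall from \cite[Sections 4 and 5]{CPS} that bounded solutions of \eqref{eq:obs} have locally bounded derivatives $D^2w$ and $\pa_tw$, and that
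\begin{equation}\label{eq:nondeg}
\sup_{Q_r^-(X)}w\geq c_d\,r^2\qquad\mbox{ for }X\in\overline\Omega .
\end{equation}
In particular, the rescalings at free boundary points are bounded by $C(|x|^2+|t|)$, they are locally precompact, and their limits solve \eqref{eq:obs}. The derivatives $D^2w$ and $\pa_tw$ vanish almost everywhere in $K$.

After a rescaling, we assume from now on that $(0,0)\in\pa\Omega$, that $w$ is a solution in $Q_4$ with $|D^2w|+|\pa_tw|\leq C$, and that \eqref{eq:EKM} holds in $Q_4$. Constants may depend on $w$.

\begin{proposition}\label{prop:conv}
There are $C_0\geq1$ and $r_0>0$ such that $s+C_0|x|^2$ is convex in $B_{r_0}$ and, for every unit vector $e\in\RR^d$,
\begin{equation}\label{eq:conv}
\pa_{ee}w\geq-C_0\eta,\qquad\pa_t\eta\leq C_0\eta\qquad\mbox{ in }\Omega\cap Q_{r_0}.
\end{equation}
\end{proposition}

We begin with a bound on second differences in space and time.

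\begin{lemma}\label{lem:diff}
There is $C_1>0$ such that, for all $X\in Q_2$ and all small $\xi\in\RR^{d+1}$,
$$w(X+\xi)+w(X-\xi)-2w(X)\geq-C_1|\xi|^2.$$
\end{lemma}
\begin{proof}
Let $f(X)=|\xi|^{-2}\big(2w(X)-w(X+\xi)-w(X-\xi)\big)_+$. Where $f>0$ we have $w>0$, and so $\HH f\geq0$. Hence $f$ is subcaloric. Since $w$ is Lipschitz, $f\leq C/|\xi|$.

Let $2\leq\rho<\rho+r\leq3$, and let $X=(x,t)\in\Omega\cap Q_\rho$. By \eqref{eq:nondeg}, there is a point $(y,t')\in Q_{r/2}^-(X)$ at which $w\geq cr^2$. The bound on $D^2w$ shows that $w(\cdot,t')>0$ in $B_{2\delta r}(y)$ for a fixed $\delta\in(0,\frac18)$. As $w$ is nonincreasing in time, we get $Q_{2\delta r}(Y)\subset\Omega$ for $Y=(y,t-r^2/2)$.

In this cylinder $\eta$ is caloric and bounded, so $|D^2_{x,t}w|\leq Cr^{-2}$ in $Q_{3\delta r/2}(Y)$. If $|\xi|\leq\delta^2r^2/4$, this gives $f\leq Cr^{-2}$ in $Q_{\delta r}(Y)$. If $|\xi|>\delta^2r^2/4$, the same bound follows from $f\leq C/|\xi|$. The weak Harnack inequality, applied to $\sup_{Q_r^-(X)}f-f$, now bounds $f(X)$ and yields
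$$\sup_{Q_\rho}f\leq(1-c)\sup_{Q_{\rho+r}}f+Cr^{-2},$$
with constants independent of $\xi$. Iterate with radii $r_j=(1-\vartheta)\vartheta^j$, where $1-c<\vartheta^2<1$. Since $f$ is bounded, we obtain $\sup_{Q_2}f\leq C_1$.
\end{proof}

The next lemma is the parabolic form of an argument from \cite{C}.

\begin{lemma}\label{lem:comp}
Let $\eps_0=1/(16d+8)$, and let $w\leq M$ be any solution of \eqref{eq:obs} in $Q_1^-$. Let $u$ be continuous and supercaloric in $\Omega\cap Q_1^-$, with $\liminf u\geq0$ at the points of $\pa\Omega$. Assume that
$$u\geq-\eps_0\ \mbox{ in }\Omega\cap Q_1^-,\qquad u\geq M\ \mbox{ in }\{w\geq\eps_0\}\cap Q_1^-.$$
Then $u\geq0$ in $\Omega\cap Q_{1/2}^-$.
\end{lemma}
\begin{proof}
We have $u-w\geq-2\eps_0$ in $\Omega\cap Q_1^-$. Given $X_1=(x_1,t_1)\in\Omega\cap Q_{1/2}^-$, the function
$$u-w+\frac{|x-x_1|^2+t_1-t}{2d+1}$$
is supercaloric in $\Omega\cap Q_{1/2}^-(X_1)$. Its lower limit is nonnegative on $\pa\Omega$ and on the parabolic boundary of $Q_{1/2}^-(X_1)$. By the minimum principle, $u(X_1)\geq w(X_1)$.
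\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
For a large constant $N$ and for $\xi$ small, with $N|\xi|^2\leq1$, let
$$\tilde w(x,t)=w(x,t+N|\xi|^2),\qquad u(X)=\frac{w(X+\xi)+w(X-\xi)-2\tilde w(X)}{|\xi|^2}.$$
The function $u$ is continuous, it is supercaloric in $\{\tilde w>0\}$, and it is nonnegative on $\{\tilde w=0\}$. By Lemma \ref{lem:diff} and since $\tilde w\leq w$, we have $u\geq-C_1$ in $Q_2$.

By \eqref{eq:mon}, $\eta\geq c_1>0$ on the compact set $\{w\geq\eps_0\}\cap\overline{Q_3}$. Hence $u\geq2Nc_1-C_1$ in $\{\tilde w\geq\eps_0\}\cap Q_2$. For $N$ large, independently of $\xi$, we can apply Lemma \ref{lem:comp} to $\tilde w$ and $\eps_0u/C_1$ in each cylinder $Q_1^-(X)$ with $X\in Q_1$. We find
\begin{equation}\label{eq:mid}
2w(x,t+N|\xi|^2)\leq w(X+\xi)+w(X-\xi)\qquad\mbox{ for }X=(x,t)\in Q_1.
\end{equation}
Expanding \eqref{eq:mid} as $\xi\to0$ at a point of $\Omega$ gives \eqref{eq:conv}.

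Next, choose $X\pm\xi=(x\pm y,s(x\pm y))$, with $x$ and $y$ small. Then $|\xi|\leq C|y|$ because $s$ is $C^1$, and the right-hand side of \eqref{eq:mid} vanishes. Therefore
$$s(x)\leq\tfrac12\big(s(x+y)+s(x-y)\big)+C|y|^2,$$
which is the required convexity.
\end{proof}

The convexity inequality and the first bound in \eqref{eq:conv} are invariant under parabolic rescaling. Semiconvexity also lets us pass from convergence of solutions to convergence of freezing times.

\begin{lemma}\label{lem:limit}
Let $X_n=(x_n,s(x_n))$ with $x_n\to0$, let $r_n\to0$, and assume that $w_n=w_{X_n,r_n}$ converges locally uniformly to $W_q$. Then
$$s_n(x)=r_n^{-2}\big(s(x_n+r_nx)-s(x_n)\big)\longrightarrow q\qquad\mbox{ in }C^1_{\rm loc}(\RR^d).$$
If $\na q(0)\neq0$, then $X_n$ is regular for large $n$, and $D^2s(x_n)\to D^2q$.
\end{lemma}
\begin{proof}
If $t<q(x)$, then $w_n(x,t)>0$ for large $n$. If $t>q(x)$, then $W_q$ vanishes near $(x,t)$, and \eqref{eq:nondeg} gives $w_n(x,t)=0$ for large $n$. So $s_n\to q$ pointwise. Since $s_n+C_0|x|^2$ is convex and $q$ is smooth, the convergence holds in $C^1_{\rm loc}$.

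Suppose now that $\na q(0)$ is a positive multiple of $e_1$. In a fixed neighborhood of the origin, $\{w_n>0\}=\{x_1>\gamma_n(x',t)\}$, where $\gamma_n$ converges in $C^1$. By \eqref{eq:EKM}, all free boundary points in this neighborhood are regular. The functions $\pa_iw_n$ and $\eta_n=-\pa_tw_n$ are caloric above the graph, they are uniformly bounded, and they vanish on the graph. On compact subsets of $\{W_q>0\}$, the functions $\eta_n$ are uniformly positive. Differentiating the identity $\na w_n(x,s_n(x))=0$ shows that $\na w_n/\eta_n=\na s_n$ on the graph.

We use the boundary Harnack estimates for the quotient of two bounded caloric functions vanishing on a graph $\gamma$, the denominator being positive. If $\gamma$ is Lipschitz, the quotient is H\"older continuous up to the graph \cite{ACS,T}. If $\gamma$ is in the parabolic class $C^{k,\alpha}$, $k\geq1$, then so is the quotient \cite{BG,Ku}. In a smaller cylinder, the bounds depend only on the norm of $\gamma$, on upper bounds for the two functions, and on an interior lower bound for the denominator at an earlier time.

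Since $\pa_t\gamma_n=1/\pa_1s_n$ and $\na'\gamma_n=-\na's_n/\pa_1s_n$, the first estimate bounds $\gamma_n$ in $C^{1,\alpha}$. The second turns a bound in $C^{k,\alpha}$ into a bound in $C^{k+1,\alpha}$. Hence $\gamma_n$ is bounded in every $C^k$ near the origin, and so is $s_n$. Thus $D^2s(x_n)=D^2s_n(0)\to D^2q$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}
The freezing time is smooth near regular points, so only singular points need attention. In this section the origin is a singular point, with blow-up $p$ as in \eqref{eq:p}. We first show that $m>0$, which makes the explicit solutions available. We then compare $w$ with them near the origin.

\subsection{Exclusion of stationary points}

\begin{proposition}\label{prop:dyn}
We have $m>0$.
\end{proposition}

We assume throughout this subsection that $m=0$. The idea is that ice cannot lower $\eta$ from one scale to the next without also improving the lower bound on $\pa_{ee}w/\eta$ in a certain direction $e$. This ratio can only improve by a finite amount, and so $\eta$ cannot tend to zero.

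Since $s(0)=0$ and $\na s(0)=0$, Proposition \ref{prop:conv} gives $s\geq-C_0|x|^2$. Thus, near the origin, the water contains the scale-invariant region
$$\mathcal C=\{t<-C_0|x|^2\}.$$
We set $\theta(r)=\eta(0,-r^2)$. All radii below are small, and constants do not depend on them.

\begin{lemma}\label{lem:theta}
We have $\theta(2r)\leq C\theta(r)$, $\sup_{Q_r}\eta\leq C\theta(r)$, and
\begin{equation}\label{eq:below}
\eta(x,t)\geq c\,\theta(r)\qquad\mbox{ if }\ 4C_0|x|^2\leq r^2,\quad -2r^2\leq t\leq-r^2 .
\end{equation}
Moreover, $\theta(r)\to0$ as $r\to0$, and $\theta(r)\geq cr^N$ for some $N$.
\end{lemma}
\begin{proof}
The first bound is the Harnack inequality in $\mathcal C$. If $(x,t)\in\Omega\cap Q_r$, the vertical segment below this point lies in $\Omega$. By \eqref{eq:conv} and the Harnack inequality in $\mathcal C$,
$$\eta(x,t)\leq C\eta\big(x,-(2C_0+2)r^2\big)\leq C\theta(r).$$
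In particular, $\theta(r)$ and $\theta(r')$ are comparable when $r$ and $r'$ are. The Harnack inequality starting from $(0,-4r^2)$ then gives \eqref{eq:below}, and iterating the first bound gives $\theta(r)\geq cr^N$. Finally, \eqref{eq:below} and $m=0$ yield $c\,r^2\theta(r)\leq w(0,-2r^2)=o(r^2)$.
\end{proof}

\begin{lemma}\label{lem:bh}
There is $\kappa\in(0,1)$ such that every nonnegative caloric function $u$ in $\Omega\cap Q_{2r}^-$ satisfies
$$u\geq c\,\frac{u(0,-r^2)}{\theta(r)}\,\eta\qquad\mbox{ in }\Omega\cap Q^-_{\kappa r}.$$
\end{lemma}
\begin{proof}
Let $T=4C_0+4$ and $\kappa=1/(2\sqrt T)$. Write $\theta=\theta(r)$, and rescale so that $r^2=T$. The rescaled solution satisfies $w\leq M$ and $|\na w|\leq C$ in $Q_2$, uniformly in $r$.

If $(x,t)\in Q_1^-$ and $w(x,t)\geq\eps_0$, then $B_\delta(x)\times[-T,t]\subset\Omega$ for a fixed $\delta>0$. We apply the Harnack inequality in $\mathcal C$ from $(0,-T)$ to $(x,1-T)$, and then along this tube. It gives $u(x,t)\geq c_2u(0,-T)$, and we may assume that this number is positive.

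The difference quotient $\eta^\eps=\big(w(x,t)-w(x,t+\eps)\big)/\eps$ is continuous, vanishes on $K$, and is subcaloric in $\Omega$. By Lemma \ref{lem:theta}, $0\leq\eta^\eps\leq C_2\theta$ in $Q_1^-$. Lemma \ref{lem:comp} therefore applies to
$$(M+\eps_0)\frac{u}{c_2u(0,-T)}-\eps_0\frac{\eta^\eps}{C_2\theta}.$$
We conclude by letting $\eps\to0$.
\end{proof}

Given a cutoff $\zeta(x)$, with $0\leq\zeta\leq1$ and $\zeta=1$ near $0$, we write
$$\langle f\rangle_\tau=\int f(x,-\tau)\,\zeta(x)\,G(x,\tau)\,dx.$$

\begin{lemma}\label{lem:dir}
There is a unit vector $e$ such that, for all small $r$,
$$\Lambda(r):=\sup_{\Omega\cap Q_r^-}\frac{-\pa_{ee}w}{\eta}\geq\frac1{4d}.$$
\end{lemma}
\begin{proof}
Let $L=\ker A$, which has dimension $k\leq d-1$. Let $x_\perp$ be the projection of $x$ on $L^\perp$, and split $\Delta=\Delta_L+\Delta_\perp$. If the lemma fails for every vector of an orthonormal basis of $L$, or if $L=\{0\}$, then
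\begin{equation}\label{eq:contra}
\Delta_Lw\geq-\eta/4\qquad\mbox{ a.e. in }Q_{r_1}^-
\end{equation}
for some $r_1>0$.

Let $\eps=1/(2d)$. If $(x,t)\in K$ and $t\leq0$, then $0=w(x,0)=\frac12Ax\cdot x+o(|x|^2)$. After decreasing $r_1$, we thus have $|x_\perp|^2\leq\eps|x|^2$ on $K\cap Q^-_{r_1}$. At such points, the operator $\mathcal D=\Delta_\perp-\eps\Delta$ satisfies
$$\mathcal DG=\Big(\frac{|x_\perp|^2-\eps|x|^2}{4\tau^2}-\frac{d-k-\eps d}{2\tau}\Big)G\leq0 .$$
Take $\zeta$ supported in $B_{r_1}$. Since $\langle\mathcal Dw\rangle_\tau=\int w\,\mathcal D(\zeta G)$ and $\HH w=1-\chi_K$, integration by parts gives
$$\frac d{d\tau}\langle\mathcal Dw\rangle_\tau=-\int\chi_K(x,-\tau)\,\zeta\,\mathcal DG\,dx+O(e^{-c/\tau})\geq-Ce^{-c/\tau}.$$
As $\tau\to0$ we have $\langle\mathcal Dw\rangle_\tau\to\mathcal Dp=1-\eps$. Hence $\langle\mathcal Dw\rangle_\tau\geq1-\eps-Ce^{-c/\tau}$.

Now $\mathcal D=(1-\eps)\Delta-\Delta_L$ and $\Delta w\leq1-\eta$. So for almost every small $\tau$,
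$$\langle\Delta_Lw\rangle_\tau\leq-\tfrac12\langle\eta\rangle_\tau+Ce^{-c/\tau}.$$
Together with \eqref{eq:contra}, this gives $\langle\eta\rangle_\tau\leq Ce^{-c/\tau}$. But Lemma \ref{lem:theta} gives $\langle\eta\rangle_\tau\geq c\,\tau^{N/2}$, a contradiction.
\end{proof}

We take $e=e_1$ and write $x=(x_1,x')$. The function $\Lambda$ is nondecreasing, with values in $[\frac1{4d},C_0]$. The next lemma is the main step. It bounds the volume fraction of ice,
$$J(r)=r^{-d}\,\big|\{x\in B_r\,;\ s(x)\leq0\}\big|,$$
by the variation of $\Lambda$.

\begin{lemma}\label{lem:J}
With $r_j=2^{-j}$ and $j_0$ large, we have $\sum_{j\geq j_0}J(r_j)/\theta(r_j)<\infty$.
\end{lemma}
\begin{proof}
Let $\delta=1/(20\sqrt{C_0})$, and let $M\geq2$ be a constant to be fixed in Step 1. Set
$$\Lambda=\Lambda\big((M+3)r\big),\qquad u=\pa_{11}w+\Lambda\eta,\qquad \omega(r)=\Lambda\big((M+3)r\big)-\Lambda(\kappa r/5).$$
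Since the function $\Lambda(\cdot)$ is monotone and bounded, $\omega(r)\to0$ as $r\to0$ and $\sum_j\omega(r_j)<\infty$. It is therefore enough to prove that $J(r)\leq C\omega(r)\theta(r)$.

The function $u$ is nonnegative and caloric in $\Omega\cap Q^-_{(M+3)r}$. Lemma \ref{lem:bh}, applied with radius $r/5$, gives
\begin{equation}\label{eq:uref}
u(0,-r^2/25)\leq C\omega(r)\theta(r).
\end{equation}
We write $\theta$, $\omega$, $J$ for the values at $r$, and we rescale so that $r=1$.

\smallskip
\noindent{\bf Step 1.} \emph{If $M$ is large and $r$ is small, there is a point $x^*$ with $|x^*_1|\leq M+1$, $|(x^*)'|\leq\delta$ and $s(x^*)\leq-1$.}

If not, the tube $\{|x_1|\leq M+1,\ |x'|\leq\delta\}\times[-4,-1]$ lies in $\Omega$. The Harnack inequality in this tube and in $\mathcal C$ gives, for $|y|\leq M$,
$$u(ye_1,-2)\leq C_M\,\omega\,\theta,\qquad\eta(ye_1,-2)\geq c_M\,\eta(0,-3)\geq c_M'\,\theta.$$
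For small $r$, it follows that $\pa_{11}w=u-\Lambda\eta\leq-\eta/(8d)$ at these points. By Lemma \ref{lem:theta}, $w(0,-2)=\int_{-2}^0\eta(0,t)\,dt\leq C\theta$. Using \eqref{eq:below} for $|y|\leq1/(2\sqrt{C_0})$, we get
\begin{align*}
0\leq w(Me_1,-2)+w(-Me_1,-2)&=2w(0,-2)+\int_{-M}^M(M-|y|)\,\pa_{11}w(ye_1,-2)\,dy\\
&\leq C\theta-c(M-1)\theta,
\end{align*}
where $C$ and $c$ do not depend on $M$. This is impossible for large $M$. We now fix $M$.

\smallskip
\noindent{\bf Step 2.} \emph{The set $E=\{|x_1|\leq M+1,\ |x'|\leq2\delta,\ s(x)\leq-\frac12\}$ satisfies $|E|\geq cJ$.}

Fix $\mu\in(0,\delta]$ with $\mu\big(1+C_0(M+3)^2\big)\leq\frac12$. If $x\in B_1$ and $s(x)\leq0$, semiconvexity gives
$$s\big((1-\mu)x^*+\mu x\big)\leq-(1-\mu)+C_0\mu|x-x^*|^2\leq-\tfrac12 .$$
Thus $E$ contains a homothetic copy of $B_1\cap\{s\leq0\}$ with ratio $\mu$.

\smallskip
\noindent{\bf Step 3.} \emph{We have $|E|\leq Cu(0,-1/25)$.}

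In $Q^-_{M+3}$, the function $u$ is bounded and nonnegative almost everywhere, and $\HH u=-(\pa_{11}-\Lambda\pa_t)\chi_K$. So for every $C^2$ function $\phi$ with compact support in this cylinder,
\begin{equation}\label{eq:test}
\iint_K(\pa_{11}\phi+\Lambda\pa_t\phi)=-\iint u\,(\Delta\phi+\pa_t\phi).
\end{equation}
We choose
$$\phi=e^{Nt}a(t)\,\psi\Big(\frac{x_1}{l(t)}\Big)\psi\Big(\frac{|x'|}{3\delta}\Big),\qquad\psi(z)=(1-z^2)_+^4 .$$
Here $l$ is smooth and nonincreasing, with $l=M+2$ for $t\leq-0.4$ and $l=3\delta$ for $t\geq-0.3$. The cutoff $a\geq0$ is smooth and supported in $[-0.6,-0.2]$. It is nondecreasing for $t\leq-0.3$, and it equals $1$ on $[-0.5,-0.3]$.

For every $b>0$ we have $\psi''-b|\psi'|\geq-C_b\psi$. Likewise, the Laplacian of the last factor of $\phi$ is bounded below by $-C$ times that factor. Since $\Lambda\in[\frac1{4d},C_0]$, we can fix $N$ so large that
$$\pa_{11}\phi+\Lambda\pa_t\phi\geq\phi,\qquad\Delta\phi+\pa_t\phi\geq0\qquad\mbox{ for }t\leq-0.3 .$$
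The remaining part of the support of $\phi$ lies in $\{C_0|x|^2\leq0.045\}\times[-0.3,-0.2]$, which is a compact subset of $\mathcal C$. This set contains no ice, and $u\leq Cu(0,-1/25)$ on it by the Harnack inequality. Hence \eqref{eq:test} gives $\iint_K\phi\leq Cu(0,-1/25)$. Since $E\times[-0.5,-0.4]\subset K$ and $\phi\geq c$ there, Step 3 follows.

\smallskip
Steps 2 and 3, together with \eqref{eq:uref}, give $J\leq C\omega\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dyn}]
Take $\zeta$ supported in $B_{r_{j_0}}$. The distribution $\HH\eta=\pa_t\chi_K$ is the image of the Lebesgue measure under $x\mapsto(x,s(x))$. Testing it against $\zeta(x)G(x,-t)$, we find for almost all small $\tau'<\tau$
$$\langle\eta\rangle_\tau-\langle\eta\rangle_{\tau'}\leq\int_{\{-\tau\leq s\leq-\tau'\}}\zeta(x)\,G(x,-s(x))\,dx+Ce^{-c/\tau}.$$
Choose such times $\tau_j\in[r_j^2,2r_j^2]$, and let $\Theta_j=\langle\eta\rangle_{\tau_j}$. By Lemma \ref{lem:theta}, $\Theta_j\geq c\,\theta(r_j)$ and $\Theta_j\to0$.

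Splitting the integral into dyadic annuli, we get
$$\Theta_j-\Theta_{j+1}\leq C\sum_{i=0}^{j-j_0}e^{-c4^i}J(r_{j-i})+Ce^{-c4^j}.$$
We divide by $\Theta_j$ and use the bounds $\theta(r_{j-i})\leq C^i\theta(r_j)$ and $\theta(r_j)\geq c\,r_j^N$. Lemma \ref{lem:J} then gives
$$\sum_j\Big(1-\frac{\Theta_{j+1}}{\Theta_j}\Big)_+<\infty .$$
As every $\Theta_j$ is positive, this implies $\liminf\Theta_j>0$, a contradiction.
\end{proof}

\subsection{Passage to the limit with moving centers}
We now know that $m>0$ at every singular point. Let $S=\mathcal S(A)$.

Any limit of $w_{0,r}$ as $r\to0$ solves \eqref{eq:obs} in $\RR^{d+1}$ and equals $p$ for $t\leq0$. By Proposition \ref{prop:explicit} (2) and Lemma \ref{lem:uniq}, it is $W_q$ with $q=\frac12Sx\cdot x$. Lemma \ref{lem:limit} then gives $r^{-1}\na s(rx)\to Sx$ locally uniformly. Thus $\na s$ is differentiable at the origin, and $D^2s(0)=S$. The same holds at every singular point, which proves statement (2) of Theorem \ref{thm:1} and shows that $s$ is twice differentiable everywhere. The continuity of $D^2s$ will follow from the next proposition.

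\begin{proposition}\label{prop:limit}
Let $X_n=(x_n,s(x_n))$ with $x_n\to0$. Along a subsequence, one of the following holds.
\begin{enumerate}
\item The points $X_n$ are singular, and their blow-ups converge to $p$.
\item There are radii $r_n\to0$ such that $w_{X_n,r_n}\to W_q$ locally uniformly, where $q(x)=\beta\cdot x+\frac12Sx\cdot x$ and $\beta\neq0$.
\end{enumerate}
\end{proposition}

Fix a cutoff $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_1$. Given a free boundary point $X_1=(x_1,t_1)$ close to the origin, set for $\sigma\leq0$
$$v(x,t)=\zeta(x)\big(w(x_1+x,t_1+t)-p(x,t)\big),\qquad V(y,\sigma)=e^{-\sigma}v(e^{\sigma/2}y,-e^\sigma).$$
We work in $L^2(d\gamma)$, where $d\gamma=G(y,1)\,dy$, and we denote its norm by $\|\cdot\|$. We have $|V|\leq C(1+|y|^2)$ and
\begin{equation}\label{eq:V}
\pa_\sigma V=(\mathcal L-1)V-\chi+\mathcal E,\qquad\mathcal L=-\Delta+\tfrac12y\cdot\na .
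\end{equation}
Here $\chi$ is the indicator of the part of the ice where $|x|<1$, written in the variables $(y,\sigma)$. The cutoff error satisfies $\|\mathcal E\|\leq\mathrm e(\sigma)$, where $\mathrm e(\sigma)$ denotes any function of the form $C\exp(-ce^{-\sigma})$, with constants independent of $X_1$.

The operator $\mathcal L$ is self-adjoint, and its eigenfunctions are the Hermite polynomials, those of degree $j$ having eigenvalue $j/2$. Let $\Pi$ be the orthogonal projection on affine functions, and set
$$h=\|V\|^2,\qquad g=\|\Pi V\|^2,\qquad \mathcal I=\int\chi\,d\gamma .$$

\begin{lemma}\label{lem:modes}
There is $C_3=C_3(d)\geq1$ such that
\begin{equation}\label{eq:g}
\mathcal I\leq h/m^2,\qquad g'\leq-\tfrac12g+C_3\mathcal I^{3/2}+\mathrm e(\sigma).
\end{equation}
Let $\eps=m^3/(16C_3)$. If $h\leq\eps^2$ on $[\sigma,\sigma']$, then
\begin{equation}\label{eq:hg}
h(\sigma)\leq4g(\sigma)+h(\sigma')+\mathrm e(\sigma').
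\end{equation}
\end{lemma}
\begin{proof}
Where $\chi=1$, we have $V=-p(y,-1)\leq-m$. This gives the bound on $\mathcal I$. Together with \eqref{eq:V}, it also gives
$$h'\geq-2g+2m\mathcal I-\mathrm e(\sigma).$$
By H\"older's inequality, $\|\Pi\chi\|\leq C_d\mathcal I^{3/4}$. Since $\mathcal L-1\leq-\frac12$ on affine functions, we get
$$g'\leq-g+2C_d\,g^{1/2}\mathcal I^{3/4}+\mathrm e(\sigma),$$
and \eqref{eq:g} follows. If $h\leq\eps^2$, then $\mathcal I^{1/2}\leq\eps/m$, and so
$$(h-4k)'\big|_{k=g}\geq2m\mathcal I-4C_3\mathcal I^{3/2}-\mathrm e(\sigma)\geq-\mathrm e(\sigma).$$
Integrating this bound on $(h-4g)'$ from $\sigma$ to $\sigma'$ gives \eqref{eq:hg}.
\end{proof}

Inequality \eqref{eq:hg} says that $w$ can move away from $p$ only through the affine modes. These are exactly the parameters of the family in Proposition \ref{prop:explicit} (3).

\begin{lemma}\label{lem:ident}
Let $w_\infty\leq C(|x|^2+|t|)$ be a solution of \eqref{eq:obs} in $\RR^{d+1}$. Define $V$, $h$, $g$ from $v=w_\infty-p$, without cutoff. If $h\leq\min(\eps^2,4g)$ for all $\sigma\geq0$, then $w_\infty=W_q$ for some $q$ with $D^2q=S$.
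\end{lemma}
\begin{proof}
Now \eqref{eq:V} and \eqref{eq:g} hold for all $\sigma$ without error terms, $\chi$ being the indicator of the whole ice. For $\sigma\geq0$ we have
$$C_3\mathcal I^{3/2}\leq C_3\,\frac{\eps}{m}\,\frac{4g}{m^2}=\frac g4 .$$
So $g'\leq-g/4$, and $h\leq Ce^{-\sigma/4}$. In other words, $\|w_\infty-p\|_\tau\leq C\tau^{7/8}$ for $\tau\geq1$.

Since $p$ solves \eqref{eq:obs} for $t\leq0$, Lemma \ref{lem:uniq} gives $|w_\infty-p|\leq CR^{7/4}$ in $Q_R^-$ for $R\geq1$. At a point $(x,-\tau)$ of the ice with $\tau\geq1$, we therefore have
$$m\tau\leq p(x,-\tau)\leq C(|x|^2+\tau)^{7/8}.$$
For large $\tau$ this forces $|x|^2\geq c\,\tau^{8/7}$. Hence $\|\chi\|\leq C\exp(-ce^{\sigma/7})\leq Ce^{-2\sigma}$.

We return to \eqref{eq:V}. The function $V^\perp=V-\Pi V$ satisfies $\frac d{d\sigma}\|V^\perp\|\geq-\|\chi\|$ and tends to zero as $\sigma\to\infty$. So $\|V^\perp\|\leq Ce^{-2\sigma}$. Writing $\Pi V=a_0+a\cdot y$, we also have
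$$a_0'=-a_0+O(e^{-2\sigma}),\qquad a'=-\tfrac12a+O(e^{-2\sigma}).$$
Thus $a_0=b_0e^{-\sigma}+O(e^{-2\sigma})$ and $a=b\,e^{-\sigma/2}+O(e^{-2\sigma})$ for some $b_0\in\RR$ and $b\in\RR^d$. With $\ell(x)=b_0+b\cdot x$, this means that
$$\|w_\infty-p-\ell\|_\tau\leq C/\tau .$$
Proposition \ref{prop:explicit} (3) provides $q$ with $D^2q=S$ and $\|w_\infty-W_q\|_\tau\to0$. By Lemma \ref{lem:uniq}, $w_\infty=W_q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Let $h_n$, $g_n$ be the functions associated with the center $X_n$, and let $h_0$ be the one associated with the origin. Then $h_n\to h_0$ locally uniformly, and $h_0(\sigma)\to0$ as $\sigma\to-\infty$. Fix $\bar\sigma<0$ such that $h_0\leq\eps^2/2$ on $(-\infty,\bar\sigma]$, and define
$$\sigma_n=\sup\{\sigma\leq\bar\sigma\,;\ h_n(\sigma)\geq\eps^2\}\in[-\infty,\bar\sigma].$$
We have $\sigma_n\to-\infty$. By \eqref{eq:hg}, for large $n$,
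\begin{equation}\label{eq:hn}
h_n(\sigma)\leq4g_n(\sigma)+h_n(\sigma')+\mathrm e(\sigma')\qquad\mbox{ whenever }\sigma_n\leq\sigma\leq\sigma'\leq\bar\sigma .
\end{equation}
The sum of the last two terms tends to zero if we let first $n\to\infty$ and then $\sigma'\to-\infty$. After passing to a subsequence, there are two cases.

\medskip
\noindent{\bf Case 1: $\sigma_n=-\infty$ for all $n$.}
Every blow-up at $X_n$ is then within distance $\eps$ of $p$ in the norm $\|\cdot\|_1$. A half-space solution vanishes on a set of $\gamma$-measure $\frac12$, so its distance to $p$ is at least $m/\sqrt2>\eps$. Hence $X_n$ is singular. Let $p_n$ be its blow-up.

Every polynomial of the form \eqref{eq:p} is even in $x$ and has $\gamma$-mean $m+\tr A=1$ at $t=-1$. So $\Pi(p_n-p)(\cdot,-1)=0$, that is, $g_n(\sigma)\to0$ as $\sigma\to-\infty$. From \eqref{eq:hn} we get
$$\|p_n-p\|_1^2\leq h_n(\sigma')+\mathrm e(\sigma'),$$
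and therefore $p_n\to p$.

\medskip
\noindent{\bf Case 2: $\sigma_n>-\infty$ for all $n$.}
Let $r_n=e^{\sigma_n/2}$. Along a subsequence, $w_{X_n,r_n}$ converges locally uniformly to a solution $w_\infty\leq C(|x|^2+|t|)$. By dominated convergence, $h_n(\sigma_n+\sigma)$ and $g_n(\sigma_n+\sigma)$ converge to the functions $h(\sigma)$ and $g(\sigma)$ associated with $w_\infty$. The definition of $\sigma_n$ and \eqref{eq:hn} give
$$h(0)=\eps^2,\qquad h\leq\min(\eps^2,4g)\ \mbox{ for }\sigma\geq0.$$
By Lemma \ref{lem:ident}, $w_\infty=W_q$ with $D^2q=S$, and by Lemma \ref{lem:limit}, $q(0)=0$. If $\na q(0)$ were zero, Proposition \ref{prop:explicit} (2) would give $w_\infty=p$ for $t\leq0$, which contradicts $h(0)=\eps^2$.
\end{proof}

We can now complete the proof of Theorem \ref{thm:1}. Let $x_n\to0$. In the first alternative of Proposition \ref{prop:limit}, the matrices $A_n$ of the blow-ups converge to $A$, and $D^2s(x_n)=\mathcal S(A_n)\to S$ by the continuity of $\mathcal S$. In the second, Lemma \ref{lem:limit} gives $D^2s(x_n)\to D^2q=S$. Every sequence tending to $0$ thus has a subsequence along which $D^2s$ converges to $D^2s(0)$. So $D^2s$ is continuous at every singular point, and $s$ is of class $C^2$. \qed

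\section{Asymptotic behavior of $w$ near the singular set}\label{sec:last}
It remains to prove Proposition \ref{prop:as}. We may assume that the singular point is the origin. Since the points $X_n$ are regular, every subsequence has a further subsequence along which the second alternative of Proposition \ref{prop:limit} holds:
$$w_{X_n,r_n}\to W_{\tilde q},\qquad\tilde q(x)=\tilde\beta\cdot x+\tfrac12Sx\cdot x,\quad\tilde\beta\neq0,\quad S=D^2s(0).$$
By Lemma \ref{lem:limit}, $\na s(x_n)/r_n\to\tilde\beta$. Hence $\rho_n/r_n\to\rho:=|\tilde\beta|$ and $\tilde\beta=\rho\beta$.

The polynomial $q(x)=\rho^{-2}\tilde q(\rho x)$ equals $\beta\cdot x+\frac12Sx\cdot x$, and it satisfies $q_\lambda(x)=\rho^{-2}\tilde q_\lambda(\rho x)$. Formula \eqref{eq:W} then gives
$$w_{X_n,\rho_n}(x,t)\longrightarrow\rho^{-2}W_{\tilde q}(\rho x,\rho^2t)=W_q(x,t).$$
The limit does not depend on the subsequence, so the whole sequence converges. \qed

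\end{document}
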